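\documentclass[12pt, leqno]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\tor}{{\rm tor}}
\newcommand{\sect}[1]{\bigskip\begin{center}{\bf #1}\end{center}}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}{\medskip\noindent{\em Proof.} }

\begin{document}

\begin{center}
{\bf \Large Massey products in Ihara theory\\[3pt] and Greenberg's generalized conjecture}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
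\end{center}

\footnote[0]{Key words: Greenberg's generalized conjecture, Ihara representation, pro-$l$ Johnson homomorphisms, Massey products, cyclotomic units, modular symbols}

{\small
{\bf Abstract.} Let $l$ be an odd prime and $N$ a positive integer. We prove Greenberg's generalized conjecture at $l$ for $\Q(\mu_{Nl^n})$ for all sufficiently large $n$, with no hypothesis on class groups or on the decomposition of $l$. We deduce it by showing that the second Galois cohomology of the cyclotomic tower is spanned by cup products and triple Massey products of cyclotomic units. The required relations among these products come from the first three Johnson homomorphisms of the Ihara representations of a line punctured at roots of unity.}

\sect{Introduction}

Let $l$ be an odd prime and $k$ a number field. Let $\tilde k$ be the compositum of all $\Z_l$-extensions of $k$, and $X(\tilde k)$ the Galois group of the maximal unramified abelian pro-$l$ extension of $\tilde k$. Greenberg's generalized conjecture ([Gr; Conjecture 3.5]) asserts that
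$$ X(\tilde k) \mbox{ is pseudo-null over } \Z_l[[\Gal(\tilde k/k)]], \leqno{(0.1)}$$
that is, its annihilator has height at least $2$. In the language of arithmetic topology, $X(\tilde k)$ is a multivariable Alexander module and (0.1) says that its Alexander invariant is trivial.

The lowest terms of the Alexander matrix of a link are Milnor invariants, or equivalently Massey products. For the closure of a pure braid they can be read from Johnson homomorphisms. Kodani, Morishita and Terashima ([KMT]) carried these notions over to the Ihara representation ([Ih]), the Galois action on the pro-$l$ fundamental group of a punctured line. In this paper we use the Johnson homomorphisms to study the relators of the Galois group itself. Our main result is the following.

\hd{Theorem A.} {\em For every odd prime $l$ and every $N\geq 1$ there is $n_0$ such that $(0.1)$ holds for $k=\Q(\mu_{Nl^n})$ for all $n\geq n_0$.}

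\medskip
In particular, every abelian field lies in a cyclotomic field satisfying (0.1). Earlier results carry hypotheses on class groups, units or Iwasawa invariants. Minardi ([Mi]) and Fujii ([Fu]) treated classes of imaginary quadratic and CM fields; see [Ng] for recent criteria. McCallum ([Mc]) proved (0.1) for $\Q(\mu_l)$ when the $l$-class group has order $l$ and a condition on units holds, and Marshall ([Ma]) carried results of this kind up the cyclotomic tower. Using the cup product of McCallum and Sharifi ([MS]), Sharifi ([S2]) proved (0.1) for $\Q(\mu_l)$ for all $l<1000$. Our method gives no explicit $n_0$, and we do not treat $l=2$.

Let $F:=\Q(\mu_{Nl^\infty})$, and let $G$ be the Galois group over $\Q$ of the maximal pro-$l$ extension of $F$ unramified outside $l$. For an odd $l$-adic character $\psi$ of $\Gal(F/\Q)$, cyclotomic units define classes in $H^1(G,\psi)$, which we call {\em cyclotomic classes}. The Soul\'e characters are examples. Theorem A is deduced from a refinement of the next result.

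\hd{Theorem B.} {\em Let $\theta:\Gal(F/\Q)\to\overline{\Q}_l^{\times}$ be a continuous character.}\\
(1) {\em If $\theta$ is even, $H^2(G,\theta)$ is spanned by cup products of cyclotomic classes.}\\
(2) {\em If $\theta$ is odd, $H^2(G,\theta)$ is spanned by triple Massey products of cyclotomic classes.}

\medskip
Part (1) is a rational form of the surjectivity conjectured in [MS] and [S3]. Fukaya and Kato proved results of this type under additional hypotheses ([FK]; see also [S4]). Part (2) is the main difficulty. By parity, cup products of cyclotomic classes cannot reach odd $\theta$. Such $\theta$ account for the plus part of the class group, which is not known to be finite, and they certainly occur when $l$ has more than one prime factor in the real subfield.

There is also a consequence for Ihara theory. Let ${\rm gr}_+(\Gal_{\Q})$ be the positive part of the graded Lie algebra over $\Z_l$ attached to the Johnson filtration for $\mathbb{P}^1\setminus\{0,1,\infty\}$ ([KMT; 3.3]). Sharifi ([S1]) obtained the ``only if'' part of the following statement assuming (0.1) for $\Q(\mu_l)$.

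\hd{Corollary C.} {\em The Lie algebra ${\rm gr}_+(\Gal_{\Q})$ is free over $\Z_l$ on the Soul\'e elements $\sigma_3,\sigma_5,\dots$ if and only if $l$ is regular.}

\medskip
Here is the plan of the paper. In Section 1, we attach a relator $w$ to each nonzero functional on $H^2(G,\theta)$. In Section 2, we regard the coefficients of $w$ as symbols for ${\rm GL}_2(\Q)$ or ${\rm GL}_3(\Q)$ and derive their relations from Johnson homomorphisms. In Section 3, we show by Chebotarev's theorem that the quadratic term of $w$ is nonzero after an auxiliary prime is added to $N$. Section 4 contains two lemmas on modular symbols. In Section 5, we remove the auxiliary prime and prove Theorem B. For odd $\theta$, the quadratic term forces the triple symbol at the auxiliary level to have a pole, whereas the vanishing of the Massey products at level $N$ would exclude all poles. In Section 6, we prove Theorem A and Corollary C.

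Several ideas are borrowed. The link between the Galois action on $\pi_1(\mathbb{G}_m\setminus\mu_N)$ and modular symbols for ${\rm GL}_2$ and ${\rm GL}_3$ is due to Goncharov ([Go]; see also [CRR]). Manin and Hecke relations for cup products of cyclotomic units appear in [MS], [Bu], [S3] and [SV]. The use of cup and Massey products to bound Iwasawa modules comes from [MS], [S2] and [LLSWW].

\medskip\noindent
{\em Notation.} We write $\chi$ for the $l$-cyclotomic character and $e(a):=\exp(2\pi ia)$, and we identify $\Z_l(1)$ with $\Z_l$ as a group. The finite adeles are $\Ad=\Q_l\times\Ad^l$. Superscripts $\pm$ denote eigenspaces of complex conjugation. We let $C$ be a finite extension of $\Q_l$, enlarged when necessary, with ring of integers $O$, and put $V_C:=V\otimes_{\Z_l}C$. Tensor and exterior products of compact modules, and of their scalar extensions to $C$, are completed. Cochains are continuous.

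\sect{1. Cyclotomic classes and relators}

\hd{1.1. The Galois groups.} We may and do assume that $N$ is {\em even} and prime to $l$. The letter $M$ denotes a multiple of $N$ prime to $l$, called the {\em level}. Let $\Omega_M$ be the maximal pro-$l$ extension of $F_M:=\Q(\mu_{Ml^\infty})$ unramified outside $l$, and set
$$G_M:=\Gal(\Omega_M/\Q),\quad \fG_M:=\Gal(\Omega_M/F_M),\quad \fX_M:=\fG_M^{\rm ab}.$$
We drop $M$ when it is understood. We have $\Gal(F_M/\Q)=\Delta\times\Gamma$ with $\Delta=(\Z/Ml)^\times$ and $\Gamma=1+l\Z_l$. Put $\gamma:=1+l$ and $\Lambda:=\Z_l[[\Gamma]]$. Let $\fX_\tor$ be the $\Lambda$-torsion submodule of $\fX$, let $\fA:=\fX/\fX_\tor$, and let $X'$ be the largest quotient of $\fX$ in which the primes over $l$ split completely. For $M|M'$ the map $\fG_{M'}\to\fG_M$ is onto, because $\Gal(F_{M'}/F_M)$ is generated by inertia groups away from $l$.

We use the following standard facts. The first follows from the theorems of Iwasawa and Ferrero--Washington ([FW], [NSW; Chapter XI]). The second expresses the finiteness of $K_2$ of rings of $l$-integers ([Ta]).

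\medskip\noindent
(1.1.1) The group $\fG$ is free pro-$l$ and $\fX$ is finitely generated over $\Lambda$. The module $\fX_\tor$ contains $\fX^+$ and is $\Z_l$-free of finite rank, and $X'$ is finitely generated over $\Z_l$. Each odd character of $\Delta$ occurs in $\fA_C$ with rank one.

\noindent
(1.1.2) No eigenvalue of $\gamma$ on $\fX_\tor$ is $\chi(\gamma)^2$ times a root of unity.

\medskip
Let $K=\Q(\mu_{Ml^n})$, $n \geq 1$. The cohomology of $\Gal(\Omega_M/K)$ with $l$-primary coefficients is the \'etale cohomology of $\mathcal{O}_K[1/l]$. If $\fG$ acts trivially on the coefficients $V$, the Hochschild--Serre spectral sequence gives
$$H^2(\Gal(\Omega_M/K),V)={\rm Hom}(\fX,V)_{\Gal(F_M/K)}. \leqno{(1.1.3)}$$
Likewise, for a character $\psi$ of $\Delta\times\Gamma$, the space $H^2(G,\psi)$ is dual to the $\psi$-eigenspace of $\fX_C$, and $H^1(G,\psi)={\rm Hom}_{\Delta\times\Gamma}(\fX,C(\psi))$ if $\psi\neq1$.

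\hd{1.2. The Kummer measure.} Let $U\subset\Q_l^k\setminus\{0\}$ be open and $\Gamma$-stable. A {\em distribution} on $U$ is an additive $C$-valued function on its compact open subsets. A {\em measure} is a distribution that is bounded on the subsets of each compact set. Let $\cM(U)$ be the space of measures. We let $\Gamma$ act on distributions by
$$(\sigma\mu)(B):=\chi(\sigma)^k\mu(\sigma^{-1}B).$$
For a character $\theta$ and a $\Lambda_C$-module $V$, put $V_\theta:=V/(\gamma-\theta(\gamma))V$. Since $\Gamma$ acts freely on $U$, the $\Lambda$-module $\cM(U)$ is torsion-free, and $\cM(U)_\theta$ is the space of measures on a transversal. Thus $U\mapsto\cM(U)_\theta$ is a sheaf on $\Gamma$-stable open sets. A measure vanishes in $\cM(U)_\theta$ exactly when it kills all compactly supported continuous $f$ with $f(\gamma\xi)=\chi(\gamma)^{-k}\theta(\gamma)f(\xi)$.

If $a\in\Q/\Z$ has nonzero $l$-part, then $1-e(a)$ is an $l$-unit. Let $\kappa(a):\fX_M\to\Z_l$ be its Kummer character, for any level with $e(a)\in F_M$. We have $\kappa(-a)=\kappa(a)$ and $\sum_{db=a}\kappa(b)=\kappa(a)$. Therefore
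$$\kappa\big(d(a+\hat\Z)\big):=\kappa(a)\qquad(d\in\Q^\times)$$
defines an additive, $\Q^\times$-invariant function on the compact open subsets $Y$ of $\Q_l^\times\times\Ad^l$. For $\sigma\in\hat\Z^\times$ it satisfies $\kappa(Y)(\sigma g)=\chi(\sigma)\kappa(\sigma^{-1}Y)(g)$.

Let $\fM_M$ be the space of measures on $Z_M:=\Z_l^\times\times M^{-1}\Z/\Z$, a free $\Lambda_C$-module of finite rank. We obtain an equivariant map $\kappa:\fX_M\to\fM_M$, which kills $\fX_\tor$. It is nonzero on the component of each odd character of $\Delta$, even after restriction to the points of $Z_M$ whose second coordinate has order $M$. This follows from $L(1,\eta)\neq0$, since the Euler factors at primes dividing $M$ are nonzero for highly $l$-ramified $\eta$. By (1.1.1),
$$\kappa:\fA_C\longrightarrow\fM \ \mbox{ is injective.} \leqno{(1.2.1)}$$
We say that a continuous function $f$ on $Z_M$ has {\em type} $\psi$ if integration against $f$ is an equivariant map $\fM\to C(\psi)$. For odd $\psi$, it defines the {\em cyclotomic class} $\kappa(f)\in H^1(G,\psi)$.

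We call a character $\psi$ of level $N$ {\em exceptional} if $\psi(\gamma)$ is $1$, $\chi(\gamma)$, or an eigenvalue of $\gamma$ on $\fX_\tor$, $X'$ or $(\fM/\fA_C)_\tor$. There are finitely many such $\psi$. By 1.1 and local duality we have the following.

\medskip\noindent
(1.2.2) Let $\psi$ be non-exceptional. Then $H^2(G,\psi)=0$. If $\psi$ is even, $H^1(G,\psi)=0$. If $\psi$ is odd, $H^1(G,\psi)$ is a line spanned by a cyclotomic class, and it maps isomorphically to $H^1(\Q_l,\psi)$.

\hd{1.3. The relator of an eigenvector.} Let $\fT\subset\fG$ be the inverse image of $\fX_\tor$. By Hopf's formula, $\fT/[\fT,\fG]$ is an extension of $\fX_\tor$ by $\wedge^2\fA$, which is embedded by commutators. Let $\fL$ be its plus part, so that
$$0\longrightarrow\wedge^2\fA\longrightarrow\fL\longrightarrow\fX^+\longrightarrow0 \leqno{(1.3.1)}$$
is exact, and let $\fN$ be the kernel of $\fT\to\fL$. The group $\fG/\fN$ is a central extension of $\fA$ by $\fL$. In its homology spectral sequence, complex conjugation acts on $H_i(\fA,H_j(\fL))$ by $(-1)^i$. Hence Hopf's formula gives, for $\fW:=(\fN/[\fN,\fG])^-$, a natural exact sequence
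$$\wedge^3\fA\longrightarrow\fL\otimes\fA\stackrel{\rm com}{\longrightarrow}\fW\longrightarrow\fX_\tor^-\longrightarrow0, \leqno{(1.3.2)}$$
where com is induced by commutators.

Let $\tau\in\fX_{N,C}$ be a nonzero eigenvector with character $\theta$, and let $\varphi_\tau$ be the corresponding functional on $H^2(G_N,\theta)$. The transfers of $\tau$, divided by $[F_M:F_N]$, form a compatible system of $\theta$-eigenvectors $\tau_M\in\fX_{M,C}$. We choose lifts $\tilde\tau_M$ of $\tau_M$ and elements $w_M$ as follows:
$$\begin{array}{lll}
\tilde\tau_M\in\fL_C, & w_M=(\gamma-\theta(\gamma))\tilde\tau_M\in(\wedge^2\fA)_C & (\theta\mbox{ even}),\\
\tilde\tau_M\in\fW_C, & w_M\in(\fL\otimes\fA)_C,\ \ {\rm com}(w_M)=(\gamma-\theta(\gamma))\tilde\tau_M & (\theta\mbox{ odd}).
\end{array}$$
We require that $\Delta$ act on both through $\theta$. At each level the choices form a nonempty affine space. Its vector space is a quotient of the $\theta|_\Delta$-part of $(\wedge^2\fA)_C$, respectively of $((\fL\otimes\fA)\oplus\wedge^3\fA)_C$. The transition maps are therefore onto, and any choice at level $N$ extends to a compatible system $(\tilde\tau,w)$. We call $w$ the {\em relator} of $\tau$.

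We define ${\rm lk}_M(\tau)$ to be the image of $w_M$ in
$$(\fM\otimes\fM)_\theta\quad(\theta\mbox{ even}),\qquad(\fX^+\otimes\fM)_\theta\quad(\theta\mbox{ odd}).$$
It is independent of the choices and linear in $\tau$. Here we use that $\wedge^3\fA$ maps to zero in $\fX^+\otimes\fA$, because the corresponding extension $\fX/\fX^-_\tor$ of $\fA$ by $\fX^+$ splits.

Put $\fN':=\fT$ if $\theta$ is even and $\fN':=\fN$ if $\theta$ is odd. Let $Z$ be a normalized $2$-cocycle on $G/\fN'$ or on $\Gal(\Omega/K)/\fN'$, where $\fG$ acts trivially on the coefficients. Then
$$Z^\natural(y,a):=Z(y,a)-Z(a,y)$$
is a linear function on $\wedge^2\fA$, respectively on $\fL\otimes\fA$. Let $\gamma'=\gamma^{l^{n-1}}$, with $n=1$ in the case of $G$.

\hd{Lemma 1.3.3.} {\em Under $(1.1.3)$, $Z$ is represented by a homomorphism whose restriction to $\fN'$ is $y\mapsto f(\gamma'y)-\gamma'f(y)$, where $f$ is a homomorphism on $\fN'/[\fN',\fG]$ that equals $\pm Z^\natural$ on commutators. In particular $\varphi_\tau(Z)=\pm Z^\natural(w_N)$ for a cocycle on $G_N/\fN'$ with values in $C(\theta)$.}

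\pf Since $\fG$ is free, it lifts to the extension defined by $Z$. The class of $Z$ is represented by the difference between this lift and its conjugate by $\gamma'$. Take for $f$, up to sign, the restriction of the lift to $\fN'$. The commutator of lifts of commuting elements $y,a$ is $Z^\natural(y,a)$. $\;\Box$

\sect{2. Johnson homomorphisms and symbols}

\hd{2.1. Lines punctured at roots of unity.} Let $r=3$ or $4$, and let $x=(x_1,\dots,x_r)\in(\Q/\Z)^r$, with $x_r=0$, be such that all differences $x_i-x_j$ $(i\ne j)$ have nonzero $l$-part. Consider the Ihara representation on the pro-$l$ fundamental group of $\mathbb{P}^1\setminus\{e(x_1),\dots,e(x_r),\infty\}$, based at the standard tangent vector at $\infty$. It is unramified outside $l$ ([HiM; Theorem 1.1.9]), so it gives an action of $\fG_M$ whenever $F_M$ contains the punctures.

Let $\fG[k]$ be the Johnson filtration and $J^x_k$ the $k$-th Johnson homomorphism ([KMT; 3.3]). Thus $J_k^x$ maps $\fG[k]$ to the lattice ${\rm Der}_k$ of degree $k$ derivations of the free Lie algebra over $\Z_l$ on $X_1,\dots,X_r$. Its kernel is $\fG[k+1]$, and commutators go to brackets. By transport of structure,
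$$J_k^{\sigma x}(\sigma g\sigma^{-1})=\chi(\sigma)^kJ^x_k(g)\qquad(\sigma\in G). \leqno{(2.1.1)}$$
Let $t_{ij}=t_{ji}$ be the derivation with $X_i\mapsto[X_i,X_j]$ and $X_j\mapsto[X_j,X_i]$ that kills the other generators. The Milnor numbers of length two are Kummer characters ([HiM; Proposition 1.2.4]), so
$$J_1^x=\pm\sum_{i<j}\kappa(x_i-x_j)\,t_{ij}. \leqno{(2.1.2)}$$
The Lie algebra $\ft=\bigoplus\ft_k$ generated over $\Q_l$ by the $t_{ij}$ is defined by the quadratic relations $[t_{ij},t_{ik}+t_{jk}]=[t_{ij},t_{km}]=0$ for distinct indices ([AT; \S3]). Let $t_{ij}^*$ be the basis dual to $t_{ij}$. The form
$$t^*_{ijk}:=t^*_{ij}\wedge t^*_{jk}+t^*_{jk}\wedge t^*_{ki}+t^*_{ki}\wedge t^*_{ij}$$
kills these relations, so it is a functional on $\ft_2$.

By (2.1.2), $\fT\subset\fG[2]$, and $J_2^x$ factors through $\fT/[\fT,\fG]$. By (1.1.2) and (2.1.1), it kills the minus part $\fX^-_\tor$ and takes values in $\ft_2$. Hence $\fN\subset\fG[3]$, the map $J_3^x$ is defined on $\fW$, and
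$$J_3^x({\rm com}(y\otimes a))=[J_2^x(y),J_1^x(a)]\qquad(y\in\fL,\ a\in\fA). \leqno{(2.1.3)}$$

\hd{2.2. Symbols of rank two.} By a {\em point} we mean a nonzero linear form on $\Q^k$ up to scalars. For a configuration $A$ of points, let $U_A\subset\Q_l^k$ be the set where none of them vanishes.

Let $\alpha\neq\beta$ be points for $k=2$. For a set $Y=\alpha^{-1}(Y_1)\cap\beta^{-1}(Y_2)$, put $m_{\alpha\beta}(Y):=\kappa(Y_1)\wedge\kappa(Y_2)$, and extend additively to all compact open $Y\subset U_{\alpha\beta}\times(\Ad^l)^2$. This functional on $\wedge^2\fA$ does not depend on the scaling of the forms, since $\kappa$ is $\Q^\times$-invariant. It is equivariant with character $\chi^2$ for an open subgroup of $\Gamma$. By (1.1.2) and (1.3.1) it has a unique extension
$$m_{\alpha\beta}(Y):\fL\longrightarrow\Q_l$$
with the same property. By uniqueness, the extension is additive in $Y$, antisymmetric in $\alpha,\beta$, and compatible with ${\rm GL}_2(\Q)$, with the Galois action and with change of level. Its denominators may be unbounded.

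\hd{Proposition 2.2.1.} {\em For distinct points $\alpha,\beta,\delta$, the functionals $(m_{\alpha\beta}+m_{\beta\delta}+m_{\delta\alpha})(Y)$ have bounded denominators.}

\pf By ${\rm GL}_2(\Q)$-equivariance we may take the forms $x_1-x_2$, $x_2-x_3$, $x_3-x_1$ with $x_3=0$. By additivity and scaling we may take $Y=x+\hat\Z^2$. Then the functional is $t^*_{123}\circ J_2^x$, because both are equivariant and they agree on $\wedge^2\fA$ by (2.1.2). Finally, $J^x_2$ takes values in a fixed lattice. $\;\Box$

\medskip
Suppose $\theta$ is even. For a compact open $X\subset(\Ad^l)^2$, define a measure on $U_{\alpha\beta}$ by
$$T(\alpha,\beta;X)(B):=m_{\alpha\beta}(B\times X)(w).$$
For fixed $\alpha,\beta,X$ a single level suffices for all $B$. By Proposition 2.2.1, evaluating the three-term sum at $\tilde\tau$ also gives a measure. Since $w=(\gamma-\theta(\gamma))\tilde\tau$, we obtain
$$T(\alpha,\beta;X)+T(\beta,\delta;X)+T(\delta,\alpha;X)=0\quad\mbox{in }\cM(U_{\alpha\beta\delta})_\theta. \leqno{(2.2.2)}$$

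\hd{2.3. Symbols of rank three.} Suppose $\theta$ is odd. Three non-collinear points $\alpha,\beta,\omega$ for $k=3$ decompose $\Ad^3$ as $\Ad^2\times\Ad$. For a compact open $X\subset(\Ad^l)^3$, define a distribution on $U_{\alpha\beta\omega}$ by
$$T(\alpha,\beta,\omega;X)(B):=(m_{\alpha\beta}\otimes\kappa)(B\times X)(w).$$
It is antisymmetric in $\alpha,\beta$, additive in $X$ and ${\rm GL}_3(\Q)$-equivariant.

Let $\mathcal{C}_0$ be the group generated by alternating symbols $[\alpha,\beta,\omega]$ of non-collinear points. For a line $P$, consider the $1$-cycles of the complete graph on its points. They are generated by the triangles $\langle\alpha,\beta,\delta\rangle:=[\alpha,\beta]+[\beta,\delta]+[\delta,\alpha]$. Let $\mathcal{C}_1$ be the direct sum of these cycle groups over all pairs $(P,\omega)$ with $\omega\notin P$. We write its generators as $\langle\alpha,\beta,\delta\rangle\otimes\omega$ and define $\partial:\mathcal{C}_1\to\mathcal{C}_0$ by $[\alpha,\beta]\otimes\omega\mapsto[\alpha,\beta,\omega]$.

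Sending $[\alpha,\beta]\otimes\omega$ to $T(\alpha,\beta,\omega;X)$ defines $T(s;X)$ for $s\in\mathcal{C}_1$. By Proposition 2.2.1, it is a {\em measure} on $U_s$.

Four lines in general position meet in six points, three on each line. A {\em quadrilateral cycle} is an element of ${\rm Ker}\,\partial$ that involves only the lines and points of one such configuration.

\hd{Proposition 2.3.1.} {\em For a quadrilateral cycle $s$, we have $T(s;X)=0$ in $\cM(U_s)_\theta$, where $U_s$ is defined by all six points.}

\pf We may take the six points to be the forms $x_i-x_j$ $(1\leq i<j\leq4)$ with $x_4=0$. Replacing each triangle by $t^*_{ijk}$ and each point by $t^*_{ij}$ turns $s$ into a functional on $\ft_2\otimes\ft_1$. The condition $\partial s=0$ says that it kills the Jacobi elements $\sum_{\rm cyclic}[a,a']\otimes a''$. As $\ft$ is quadratic, it factors through $\ft_3$. Extend it to a functional $\lambda$ on ${\rm Der}_3\otimes\Q_l$.

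By additivity and scaling, we may assume that $X$ is a coset of $\prod_{p\neq l}\Z_p^3$. For a ball $B\subset U_s$ of radius $l^{-n}$, write $B\times X=l^n(x+\hat\Z^3)$ and put $j(B):=\lambda J_3^x(\tilde\tau)$. This is a bounded function on balls. By the proof of Proposition 2.2.1, (2.1.3) and (2.1.1),
$$\pm T(s;X)(B)=\lambda J_3^x({\rm com}\,w)=\chi(\gamma)^3j(\gamma^{-1}B)-\theta(\gamma)j(B),$$
with a fixed sign. Let $f$ be continuous with compact support and $f(\gamma\xi)=\chi(\gamma)^{-3}\theta(\gamma)f(\xi)$. Reindexing the first term and using uniform continuity, we see that the Riemann sums for $\int f\,dT(s;X)$ tend to $0$. $\;\Box$

\medskip
For a lattice $L\subset\Q^k$ and $x\in M^{-1}L$, we write $x+L$ also for its closure in $(\Ad^l)^k$. If $q\nmid Nl$ is prime, $w$ is fixed by $\Z_q^\times$. So in both ranks, for $x\in N^{-1}L$ and $v\in q^{-1}L\setminus L$, we have
$$(q-1)\,T(A;x+v+L)=T(A;x+(L+\Z v))-T(A;x+L). \leqno{(2.3.2)}$$

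\sect{3. Linking with an auxiliary prime}

\hd{3.1. Reduction to cup products.} This section proves the following.

\hd{Proposition 3.1.1.} {\em We have ${\rm lk}_M(\tau)\neq0$ for $M=N$ or for $M=Nq$ with some prime $q\nmid Nl$.}

\medskip
Suppose that all these classes vanish. Scale $\tau$ so that it lies in $\fX_N\otimes O$. Let $K_n:=\Q(\mu_{Nl^n})$, and let $\zeta_n$ be primitive $Nl^n$-th roots of unity with $\zeta_{n+1}^l=\zeta_n$. We always take $n\geq m$ so large that $\theta(\gamma)^{l^{n-1}}\equiv1\bmod l^m$. By (1.1.3), evaluation at $\tau$ gives maps
$$\varphi:H^2(\mathcal{O}_{K_n}[1/l],\mu_{l^m}^{\otimes2})\longrightarrow O/l^m$$
compatible with corestriction. Their limit is a nonzero functional $\varphi$ on $H:=\varprojlim H^2(\mathcal{O}_{K_n}[1/l],\Z_l(2))$. It is equivariant with character $\theta':=\chi^2\theta^{-1}$. Recall the exact sequence
$$0\longrightarrow X'(1)\longrightarrow H\longrightarrow\bigoplus_{v|l}\Z_l(1)\longrightarrow\Z_l(1)\longrightarrow0. \leqno{(3.1.2)}$$

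Call an element of $K_n(\mu_q)^\times$ {\em circular} if it is a product of integral powers of conjugates of $1-\zeta_ne(1/q)$.

\hd{Lemma 3.1.3.} {\em Let $c$ be circular and $t\in H^1(\mathcal{O}_{K_n(\mu_q)}[1/l],\mu_{l^m})$. Assume that $t$ is circular if $\theta$ is even, and lies in the minus part if $\theta$ is odd. Then $\varphi({\rm cor}(t\cup c))=0$.}

\pf Corestriction is dual to transfer, so $\varphi\circ{\rm cor}$ is evaluation at the transfer of $\tau$. Choose an integral lift and an integral relator $w'$ of this transfer. Both $t$ and $c$ vanish on $\fN'$, and $t$ factors through $\fX^+$ in the odd case. Put $d=l^{n-1}$. Since $\gamma^d-1\equiv\gamma^d-\theta(\gamma)^d$, Lemma 1.3.3 shows that the value in question is
$$\pm(t\cup c)^\natural\Big(\sum_{i=0}^{d-1}\theta(\gamma)^{d-1-i}\gamma^iw'\Big).$$
The function $(t\cup c)^\natural$ comes from a $\gamma^d$-invariant function on the lattice of $O$-valued elements of $\fM\otimes\fM$, respectively $\fX^+\otimes\fM$. The quotient of this lattice by $\gamma-\theta(\gamma)$ has no $l$-torsion. Hence ${\rm lk}_{Nq}(\tau)=0$ implies that the image of $w'$ is divisible by $\gamma-\theta(\gamma)$ in the lattice, and the sum telescopes to $0$ modulo $l^m$. $\;\Box$

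\hd{3.2. The case where $\varphi$ is nonzero on $X'(1)$.} Let $K=K_n$, let $q$ split completely in $K$, and let $K'/K$ be the subextension of $K(\mu_q)/K$ of degree $l^m$. We write $\fq'$ for the prime of $K'$ over a prime $\fq|q$ of $K$.

\hd{Lemma 3.2.1.} {\em Let $c'$ be an $l$-unit of $K'$ with $N_{K'/K}c'=1$. Let $z\in K^\times$ have valuations divisible by $l^m$ outside $lq$, so that $z$ defines a class in $H^1(\mathcal{O}_{K'}[1/l],\mu_{l^m})$. Then ${\rm cor}(z\cup c')$ is, up to sign, the image of}
$$\sum_{\fq|q}v_\fq(z)\,[\fq]\otimes(c'\bmod\fq')\ \in\ {\rm Pic}(\mathcal{O}_K[1/l])\otimes\mu_{l^m}.$$

\pf By [Ta] and the localization sequence, $H^2(\mathcal{O}_K[1/l],\Z_l(2))$ is the kernel of the tame symbol $\partial:K_2(K)\otimes\Z_l\to\bigoplus_{v\nmid l}k(v)^\times\otimes\Z_l$, which is onto. So a class modulo $l^m$ is a pair $(a,b)$ with $\partial a=l^mb$, taken modulo the pairs $(l^my,\partial y)$. Corestriction acts by norms, and $(0,b)$ is the Gysin image $\pm\sum[v]\otimes b_v$. Over $K'$ write ${\rm div}(z)=l^m\mathfrak{a}$ away from $l$. The localization sequence is compatible with multiplication by $c'$, so $z\cup c'$ is the pair $(\{z,c'\},(c'^{\,\pm v(\mathfrak{a})})_v)$. Its norm has first entry $\{z,Nc'\}=0$. The second entry is $c'^{\,\pm v_\fq(z)}$ at $\fq|q$, and is a power of $Nc'=1$ elsewhere. $\;\Box$

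\medskip
For $a\in\fX_N$, let $\mu_a\in\Z_l[[\Delta\times\Gamma]]$ be the element whose coefficient at $\sigma\in\Gal(K_n/\Q)$ is the value at $a$ of the Kummer character of $1-\sigma^{-1}\zeta_n$. It lies in the plus part. By 1.2, we can fix $a$ such that $\varphi(a)\neq0$ and $\mu_a$ is not a zero divisor in the plus part. Indeed, we only need to avoid the kernels of finitely many nonzero maps to torsion-free groups. Let $0\neq D\in\Z_l[\gamma]$ kill $X'$, let $\iota$ be complex conjugation, and put
$$\mathbf{v}:=\mu_a\quad(\theta\mbox{ even}),\qquad \mathbf{v}:=(1-\iota)D\quad(\theta\mbox{ odd}).$$
The twist of $\mathbf{v}$ by $\sigma\mapsto\theta'(\sigma)\sigma$ is nonzero and lies in the plus part. Multiply it by $\varphi(a)$ and by the image of $\mu_a$ under inversion. The product is nonzero, so there are $m$, $n$ and $\rho\in\Gal(K_n/\Q)$ with
$$\varphi(a)\sum_{\sigma\in\Gal(K_n/\Q)}\theta'(\sigma)\,\mathbf{v}(\sigma)\,\mu_a(\rho^{-1}\sigma)\not\equiv0\bmod l^m. \leqno{(3.2.2)}$$

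Choose a prime $\fq\nmid Nl$ of $K=K_n$ of degree one whose Frobenius equals $a$ in the maximal abelian extension of exponent $l^m$ unramified outside $l$. Let $q$ be the prime below it, and let $c'$ be the norm of $1-\zeta_ne(1/q)$ to $K'$. Then $N_{K'/K}c'=1$, and $c'\equiv(1-\zeta_n)^{(q-1)/l^m}$ at all primes over $q$. We claim that there is $z$ as in Lemma 3.2.1, satisfying the condition on $t$ in Lemma 3.1.3, with
$$v_{\sigma\fq}(z)\equiv u\,\mathbf{v}(\sigma)\bmod l^m$$
for a unit $u$ independent of $\sigma$.

If $\theta$ is odd, $D\fq$ is trivial in ${\rm Pic}(\mathcal{O}_K[1/l])/l^m$. Take an element with this divisor modulo $l^m$ and apply $1-\iota$.

If $\theta$ is even, we use Thaine's construction ([Th]). Let $g$ generate $\Gal(K'/K)$, write $c'=g(b)/b$, and put $z:=N_{K'/K}b$. The divisor of $b$ away from $l$ is $g$-invariant, so $z$ is as in Lemma 3.2.1. Since $z=b^{l^m}\prod_{i<l^m}g^i(c')^{-i}$, it is circular modulo $l^m$-th powers. Let $\pi$ be a uniformizer at $q$ in $K'\cap\Q(\mu_q)$. Then $g(\pi)/\pi$ reduces to an element of order $l^m$ in $\mathbb{F}_q^\times$, and $c'\equiv(g(\pi)/\pi)^{v_{\sigma\fq}(z)}$ at the prime over $\sigma\fq$. This gives the asserted valuations.

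Extend $\rho$ to $K(\mu_q)$ trivially on $\mu_q$. By Lemma 3.2.1, $\varphi({\rm cor}(z\cup\rho c'))$ is a unit times (3.2.2). By the projection formula this contradicts Lemma 3.1.3.

\hd{3.3. The case where $\varphi$ kills $X'(1)$.} By (3.1.2), $\theta'=\chi\epsilon$ for a nontrivial character $\epsilon$ of $(\Z/N)^\times/\langle l\rangle$. After rescaling $\tau$,
$$\varphi=e_0\sum_{\delta}\epsilon(\delta)\,{\rm inv}_{\delta v}\qquad(0\neq e_0\in O),$$
where $v|l$ is fixed and $\delta$ runs over $(\Z/N)^\times/\langle l\rangle$. Accordingly, $\varphi_\tau$ is a nonzero multiple of the localization $H^2(G_N,\theta)\to H^2(\Q_l,\chi)=C$.

Suppose $\theta$ is even. Write $\theta=\psi_1\psi_2$ with $\psi_i$ odd and non-exceptional. By (1.2.2) and local duality, there are $f_i$ of type $\psi_i$ with $\varphi_\tau(\kappa(f_1)\cup\kappa(f_2))\neq0$. By Lemma 1.3.3 this number is, up to sign, the value of ${\rm lk}_N(\tau)$ on $f_1\otimes f_2$. This is a contradiction.

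Suppose $\theta$ is odd, so that $\epsilon$ is even. Choose $g\in(\Z/N)^\times$ with $\epsilon(g)\neq1$. Put $c_n:=(1-\zeta_n)(1-\zeta_n^{-1})$, and put $c_n^\epsilon:=\sum_\delta\epsilon(\delta)N_{\delta v}(c_n)$ in additive notation, where $N_{\delta v}$ is the local norm to $\Q_l(\mu_{l^n})$. This is a norm-compatible sequence fixed by $-1\in\Z_l^\times$. It is not $\Z_l$-torsion, since by 1.2 almost all of its odd specializations are localizations of nonzero cyclotomic classes, and these are nonzero by (1.2.2).

The group of norm-compatible sequences is dual to $\Q_l(\mu_{l^\infty})^\times\otimes\Q_l/\Z_l$. The latter is generated by units, because the value group is $l$-divisible. Hence there are $m$, arbitrarily large $n$, and a unit $z_0$ of $\Q_l(\mu_{l^n})$ such that the Hilbert symbol satisfies
$$e_0(\epsilon(g)-1)\,(z_0,c_n^\epsilon)\not\equiv0\bmod l^m. \leqno{(3.3.1)}$$
The primes dividing $N$ are unramified in $\Q(\mu_{l^n})$, so $g$ is the norm of a unit modulo $N$. By Chebotarev's theorem for ray classes, there is a prime element $z$ of $\Z[\mu_{l^n}]$, close to $z_0$ at $l$, whose norm is a prime $q\equiv g\bmod N$. Then $q\equiv1\bmod l^n$. Thus $t:=z/\bar z$ and $c:=|1-\zeta_ne(1/q)|^2$ satisfy the hypotheses of Lemma 3.1.3. The norm of $c$ to $K_n$ is $g(c_n)/c_n$, and $(\bar z,c_n^\epsilon)=-(z,c_n^\epsilon)$. So $\varphi({\rm cor}(t\cup c))$ is $\pm2$ times (3.3.1). This contradiction completes the proof of Proposition 3.1.1. $\;\Box$

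\sect{4. Two lemmas on modular symbols}

\hd{4.1. Reduction to unimodular symbols.} Fix a lattice $L\subset\Q^3$ and $0\neq\xi\in\Q_l^3$. In this subsection all chains are required to involve only points that do not vanish at $\xi$. A symbol is {\em unimodular} if its points are represented by a basis of the dual lattice of $L$. A generator of $\mathcal{C}_1$ is unimodular if the three terms of its boundary are. Sums of unimodular generators are also called unimodular. Parts (1) and (2) below are variants of theorems of Ash--Rudolph ([AR]) and Bykovskii ([By]).

\hd{Lemma 4.1.1.} (1) {\em Every element of $\mathcal{C}_0$ is unimodular modulo $\partial\mathcal{C}_1$.}\\
(2) {\em A unimodular element of $\partial\mathcal{C}_1$ is the boundary of a unimodular chain.}\\
(3) {\em ${\rm Ker}\,\partial$ is generated by quadrilateral cycles none of whose six points vanishes at $\xi$.}

\pf The rational forms vanishing at $\xi$ form a proper subspace. Choose a rational hyperplane that contains it and none of the finitely many given points. Represent points by vectors on one side of this hyperplane. A symbol is then an oriented simplicial cone, and no rational ray of such a cone vanishes at $\xi$.

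(1) A star subdivision of a cone along a two-dimensional face changes its symbol by a boundary. A star subdivision at an interior ray is a composite of three such moves and one inverse move. If the cone is unimodular and the new ray is the sum of two or three of its primitive generators, all these moves are unimodular. Now (1) follows from the resolution of toric singularities by star subdivisions.

(2) Choose a unimodular fan that subdivides all cones of the given element. By the weak factorization theorem ([Mo], [Wl]; see [AMR; \S6]), two unimodular fans with the same support are joined by the unimodular star subdivisions just described and their inverses. So, modulo boundaries of unimodular chains, we may replace each cone by the sum of the cones of the fan inside it. The signed characteristic function of a boundary vanishes almost everywhere. Hence the resulting sum is zero.

(3) For points $1,2,3,4$ in general position, let $z$ be the intersection of the lines $12$ and $34$, and put
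$$Q(12|34):=\langle1,2,z\rangle\otimes(3-4)+\langle3,4,z\rangle\otimes(1-2),$$
where $3-4$ and $1-2$ are formal differences. Then
$$\partial Q(12|34)=[1,2,3]-[1,2,4]+[1,3,4]-[2,3,4].$$
So $Q(12|34)+Q(13|24)$ is a quadrilateral cycle for the lines $12,34,13,24$.

Given a cycle $s$, choose a point $o$ in general position such that neither $o$ nor the intersection points used below vanish at $\xi$. On the symbols occurring in the terms of $s$, the assignment $[\alpha,\beta,\omega]\mapsto Q(\alpha\beta|\omega o)$ is alternating modulo quadrilateral cycles. It sends $\partial(\langle\alpha,\beta,\delta\rangle\otimes\omega)$ to $\langle\alpha,\beta,\delta\rangle\otimes(\omega-o)$. Since $\partial s=0$, it follows that $s$ is congruent to a cycle in which every last entry is $o$. On such chains $\partial$ is injective. $\;\Box$

\hd{4.2. A vanishing lemma.} The next lemma is of Manin--Drinfeld type, and uses only the Hecke operator at $2$. Recall that $M$ is even. A {\em box} is a triple $\mathbf{b}=(L,x,B)$, where $L\subset\Q^2$ is a lattice with $L[1/2]=\Z[1/2]^2$, $x\in M^{-1}L/L$, and $B$ is a compact open subset of $\Z_l^2\setminus l\Z_l^2$. Let $\alpha_0,\beta_0$ be the coordinate forms.

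\hd{Lemma 4.2.1.} {\em Let $\nu(\alpha,\beta;\mathbf{b})\in C$ be defined whenever $\alpha$ and $\beta$ have no zero on $B$. Assume the following.}\\
(i) $\nu(\alpha,\beta;\mathbf{b})+\nu(\beta,\delta;\mathbf{b})=\nu(\alpha,\delta;\mathbf{b})$.\\
(ii) {\em $\nu$ is invariant under ${\rm GL}_2(\Z[1/2])$.}\\
(iii) {\em $\nu$ is additive in $B$, and for $x\in M^{-1}L$ and $v\in\frac12L\setminus L$,}
$$\nu(\alpha,\beta;L+\Z v,x,B)=\nu(\alpha,\beta;L,x,B)+\nu(\alpha,\beta;L,x+v,B).$$
{\em If $B\mapsto\nu(\alpha_0,\beta_0;\Z^2,x,B)$ is bounded on $(\Z_l^\times)^2$, then it vanishes there.}

\pf Choose $k\geq1$ such that $2^k\equiv1$ modulo $l$ and modulo the odd part of $M$. Let $E\nu$ be the difference of the values of $\nu$ at $2^kB$ and at $B$. The operator $E$ preserves the hypotheses and is injective on measures. We may therefore replace $\nu$ by $E\nu$ finitely many times.

If $B$ is a ball, $h_{\mathbf{b}}(g):=\nu(\alpha,g\alpha;\mathbf{b})$ is a homomorphism on the stabilizer of $\mathbf{b}$ in ${\rm SL}(L)$, independent of $\alpha$. For general $B$ we define $h_{\mathbf{b}}$ on a small congruence subgroup by additivity. Let $L_1,L_2,L_3$ be the lattices containing $L$ with index $2$. By (iii),
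$$\sum_{i=1}^3h_{(L_i,x,B)}=h_{(L/2,x,B)}+2h_{(L,x,B)}. \leqno{(4.2.1.1)}$$
In Steps 1 and 2 we embed $C$ in $\mathbb{C}$, consider balls of a fixed radius $l^{-n}$, and argue by induction on the exponent $j$ of $2$ in the order of $x$. The number of applications of $E$ will not depend on $n$.

\smallskip
{\em Step 1: parabolic elements.} Put $u_t(a,b):=(a,b+ta)$, and put $\rho(\mathbf{b}):=t^{-1}h_{\mathbf{b}}(u_t)$ for sufficiently divisible $t$. It vanishes if $\alpha_0$ has no zero on $B$. So it depends on $B$ only through $B\cap{\rm Ker}\,\alpha_0$. For $L=\Z^2$, the maps
$$g_1(a,b)=(2a,b),\quad g_2(a,b)=(2a,b-a),\quad g_3(a,b)=(a,2b)$$
carry the $L_i$ to $L$ and conjugate $u_t$ to $u_{t/2},u_{t/2},u_{2t}$. Writing $f=(x,B)$, we get from (4.2.1.1)
$$\textstyle\frac12\rho(g_1f)+\frac12\rho(g_2f)+2\rho(g_3f)=\rho(2f)+2\rho(f).$$
If $j=0$, then $g_1f$ and $g_2f$ differ by some $u_t$ with $t\in\Z$. So the relation reads $(2-g_1^*)(g_3^*-1)\rho=0$. Since $g_1^*$ has finite order, $\rho(g_3f)=\rho(f)$.

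Let $j\geq1$ and $x=(a,b)$, and assume that $\rho=0$ for smaller $j$. If $2^j$ does not divide the order of $a$, the same holds for $g_1f$ and $g_2f$, and $4\rho(f)=\rho(g_1f)+\rho(g_2f)$. Taking $|\rho(f)|$ maximal shows that $\rho$ vanishes on all such $f$. Otherwise we may apply some $u_t$ and assume that $b$ has odd order. Then the relation again gives $\rho(g_3f)=\rho(f)$.

In both remaining cases $g_3^k$ fixes $x$, and $g_3^kB$ and $2^kB$ have the same intersection with ${\rm Ker}\,\alpha_0$. Hence $E$ kills $\rho$ for this $j$, and the induction proceeds. By (ii), we may now assume that all $h_{\mathbf{b}}$ vanish on parabolic elements.

\smallskip
{\em Step 2: cusp forms.} Each $h_{\mathbf{b}}$ is now represented by a cuspidal harmonic form on the upper half plane. Its normalized Petersson norm is invariant under ${\rm GL}_2^+(\Q)$.

For $j=0$, (4.2.1.1) says that the family $h=(h_{\mathbf{b}})$ satisfies $T_2h=(\langle2\rangle+2)h$. Here $T_2$ sums over the $L_i$, and $\langle2\rangle$ replaces $L$ by $L/2$. On the finite-dimensional space of equivariant families, $\langle2\rangle$ is unitary and commutes with $T_2$, and the adjoint of $T_2$ is $\langle2\rangle^{-1}T_2$. If $h$ has a nonzero component with $\langle2\rangle$-eigenvalue $\eta$, then $\bar\eta+2=\bar\eta(\eta+2)$, so $\eta=1$. Hence $E$ kills $h$ for $j=0$.

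For $j\geq1$, the induction hypothesis removes $L/2$ and one of the $L_i$ from (4.2.1.1). So $h_{\mathbf{b}}$ is the mean of the forms of two boxes with the same $j$. There are finitely many orbits of boxes, so we may choose $h_{\mathbf{b}}$ of maximal norm. Then the three forms coincide. Take $L=\Z^2$ and $x=(a,b)$ with $b$ of odd order, and iterate along the lattices $\Z\oplus2^{-i}\Z$. We find that $h_{\mathbf{b}}$ is invariant under $u_t$ for all $t\in Ml^n\Z[1/2]$, hence for all real $t$. Being cuspidal, it is zero.

\smallskip
{\em Step 3: conclusion.} We may now assume that all $h_{\mathbf{b}}$ vanish. For units $a,b$, let $[a,b]_n$ be the value of $\nu(\alpha_0,\beta_0;\Z^2,x,\cdot)$ on $(a,b)+l^n\Z_l^2$. Move this ball around the rectangle
$$(a,b)\to(a,b')\to(a',b')\to(a',b)\to(a,b)$$
by integral unipotent matrices congruent to $1$ modulo $M$, which fix $\alpha_0$ and $\beta_0$ alternately. Their product $g$ stabilizes the first box $\mathbf{b}$. By (i) and (ii),
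$$[a,b]_n-[a,b']_n+[a',b']_n-[a',b]_n=\nu(g^{-1}\beta_0,\beta_0;\mathbf{b})=0.$$
Thus $[a,b]_{n+i}=[a,1]_{n+i}+[1,b]_{n+i}-[1,1]_{n+i}$. Summing over the $l^{2i}$ small balls inside a ball of radius $l^{-n}$, we find that $[a,b]_n$ is $l^i$ times a bounded quantity for every $i$. So it is zero. $\;\Box$

\sect{5. Cup products and Massey products}

\hd{5.1. Even characters.}

\hd{Theorem 5.1.1.} {\em If $\theta$ is even, then ${\rm lk}_N(\tau)\neq0$. Consequently, $\fL_{M,C}$ is torsion-free over $\Lambda$ for every level $M$.}

\pf Suppose ${\rm lk}_N(\tau)=0$. The set $(\Q_l^\times)^2$ is covered by the translates of $(\Z_l^\times)^2$ under diagonal matrices with entries in $l^\Z$. By equivariance, $T(\alpha,\beta;x+L)$ vanishes in $\cM(U_{\alpha\beta})_\theta$ whenever $x\in N^{-1}L$ and $\alpha,\beta$ form a basis of the dual of $L$.

At a given $\xi\in\Q_l^2\setminus\{0\}$ at most one point vanishes, and the Farey graph remains connected when one vertex is removed. By (2.2.2), the class of $T(\alpha,\beta;x+L)$ vanishes locally, hence globally, for all $\alpha,\beta$. Then (2.3.2) gives ${\rm lk}_{Nq}(\tau)=0$ for all $q$, contrary to Proposition 3.1.1.

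Since $(\wedge^2\fA)_C$ is torsion-free, the torsion of $\fL_{N,C}$ injects into $\fX^+_C$. If it were nonzero, it would contain an eigenvector $\tilde\tau_N$, and this would give $w_N=0$. As $N$ is arbitrary, the second assertion follows. $\;\Box$

\hd{5.2. Odd characters.} Let $\theta$ be odd and $A=(\alpha,\beta,\omega)$. Let $\gamma_{12}$ act on distributions on $U_A$ by scaling the coordinates $\alpha,\beta$ only, with the twist $\chi^2$. Since $\Gamma\times\Gamma$ acts freely on $U_A$, nonzero polynomials in $\gamma_{12}$ act injectively on $\cM(U_A)_\theta$. The same holds on $U_s$ for a generator $s$ of $\mathcal{C}_1$. Let $D\ne0$ be a polynomial such that $D(\gamma)$ kills $\fX^+$ at a level where $T(A;X)$ is defined. Then $D(\gamma_{12})T(A;X)$ is a measure, and we obtain a fraction
$$\overline T(A;X):=D(\gamma_{12})^{-1}\cdot\big(\mbox{class of }D(\gamma_{12})T(A;X)\mbox{ in }\cM(U_A)_\theta\big),$$
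independent of $D$. For a generator $s$ of $\mathcal{C}_1$, the sum of its three fractions is the class of the measure $T(s;X)$. We write $\overline T(s;X)$ for this class, for every $s\in\mathcal{C}_1$.

Take for $A$ the coordinate forms, let $X$ run over $x+\Z^3$ with $x\in N^{-1}\Z^3$, and restrict to $(\Z_l^\times)^3$. This gives a fraction $\mathbf{T}$ in $(\fM_N^{\otimes3})_\theta$. The latter is a finite free module over the factorial ring
$$\mathcal{R}:=O[[\gamma_1-1,\gamma_3-1]][1/l],$$
where $\gamma_i$ acts on the $i$-th factor and $\gamma_{12}=\theta(\gamma)\gamma_3^{-1}$. By construction $\mathbf{T}$ is antisymmetric in the first two variables.

\hd{Theorem 5.2.1.} {\em The fraction $\mathbf{T}$ is not alternating in its three variables.}

\pf Suppose that it is alternating.

\smallskip
{\em Step 1: there is no pole at level $N$.} The fraction $\mathbf{T}$ has a denominator involving only $\gamma_3$. By symmetry it has one involving only $\gamma_1$. These are coprime in $\mathcal{R}$, so $\mathbf{T}\in(\fM_N^{\otimes3})_\theta$. We use equivariance as in 5.1. For every lattice $L$, every $x\in N^{-1}L$ and every $L$-unimodular $A$, it follows that $\overline T(A;x+L)$ lies in $\cM(U_A)_\theta$ and is alternating in $A$.

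\smallskip
{\em Step 2: extension to all symbols.} Fix $L$ and $x\in N^{-1}L$. Let $A\in\mathcal{C}_0$ and $\xi\in U_A$. By Lemma 4.1.1 (1), write $A=A'+\partial s$ with $A'$ unimodular. In a $\Gamma$-stable neighbourhood of $\xi$, put
$$\Psi_{L,x}(A):=\overline T(A';x+L)+\overline T(s;x+L).$$
By Lemma 4.1.1 (2) and (3), two choices of $s$ differ by a unimodular chain and quadrilateral cycles. On a unimodular chain we have $\overline T\circ\partial=\overline T$, and $\overline T$ vanishes on quadrilateral cycles by Proposition 2.3.1. So the germ at $\xi$ is independent of the choice, and the germs glue to $\Psi_{L,x}(A)\in\cM(U_A)_\theta$. The construction is ${\rm GL}_3(\Q)$-equivariant, and
$$\Psi_{L,x}(\partial s)=\overline T(s;x+L)\qquad(s\in\mathcal{C}_1). \leqno{(5.2.1.1)}$$

Let $v\in\frac12L\setminus L$ and $L':=L+\Z v$. Since $N$ is even, $x+v\in N^{-1}L$. We claim that
$$\Psi_{L',x}=\Psi_{L,x}+\Psi_{L,x+v}. \leqno{(5.2.1.2)}$$
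As $T$ is additive in $X$, the two sides agree on boundaries and on symbols that are unimodular for both lattices. Let $\alpha_1,\alpha_2,\alpha_3$ be a basis of the dual of $L$. Its symbol is $L'$-unimodular if exactly one $\alpha_i(v)$ is not an integer. If both $\alpha_1(v)$ and $\alpha_2(v)$ are not integers, use the triangle $\langle\alpha_1,\alpha_2,\alpha_1\pm\alpha_2\rangle$, with the sign chosen so that the new form does not vanish at $\xi$. This replaces the symbol by two $L$-unimodular symbols with fewer such indices. With Lemma 4.1.1 (1), this proves the claim.

Now let $M=N$ or $Nq$ be as in Proposition 3.1.1. If $M=Nq$, define
$$\Psi_{L,x+v}:=(q-1)^{-1}(\Psi_{L+\Z v,x}-\Psi_{L,x})\qquad(x\in N^{-1}L,\ v\in q^{-1}L\setminus L).$$
By (2.3.2), equivariance and the relations (5.2.1.1) and (5.2.1.2) then hold for all $x\in M^{-1}L$.

\smallskip
{\em Step 3: there is no pole at level $M$.} Fix $r_0\in\Z_l^\times$ and $x_3\in M^{-1}\Z$. Taking the product with the Dirac measure at $r_0$ gives isomorphisms
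$$\cM(U)\simeq\cM(U\times r_0\Gamma)_\theta,\qquad\fL_C\simeq(\fL\otimes\cM(r_0\Gamma))_\theta$$
for $\Gamma$-stable open $U\subset\Q_l^2\setminus\{0\}$. Apply $\kappa$ to the second factor of $w$ and restrict to $r_0\Gamma\times(x_3+\Z)$. Through the second isomorphism this gives a compatible system $y$ of elements of $\fL_C$ at the levels divisible by $M$. Let $\omega$ be the third coordinate form. Using the first isomorphism, put
$$\nu(\alpha,\beta;L,x,B):=\Psi_{L\oplus\Z,\,(x,x_3)}([\alpha,\beta,\omega])(B)-m_{\alpha\beta}(B\times(x+L))(y)$$
for a box $(L,x,B)$, with $\nu:=0$ if $\alpha=\beta$. By (5.2.1.1), the two terms have the same sum around each triangle. So $\nu$ satisfies (i) of Lemma 4.2.1. It satisfies (ii) by equivariance and (iii) by (5.2.1.2).

Let $D\ne0$ be a polynomial in $\gamma$ that kills $\fX_M^+$. Then $D\nu$ also satisfies (i)--(iii). It is bounded for the coordinate forms and $L=\Z^2$, because $Dy_M\in(\wedge^2\fA)_C$. Hence it vanishes there by Lemma 4.2.1. Since the first term of $\nu$ is a measure, we conclude that
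$$(\kappa\otimes\kappa)(Dy_M)\in D\,(\fM\otimes\fM).$$

The cokernel of the injection $(\wedge^2\fA)_C\to\fM\otimes\fM$ is $\Lambda$-torsion-free. Indeed, it is filtered by a direct summand of $(\fA\otimes\fA)_C$, by $\fA_C\otimes(\fM/\fA_C)$ and by $(\fM/\fA_C)\otimes\fM$. Each of these tensor products has a factor that is free over the principal ideal domain $\Lambda_C$, so each is torsion-free for the diagonal action. Therefore $Dy_M=Dy'$ for some $y'\in(\wedge^2\fA)_C$. By Theorem 5.1.1, $y_M=y'$, so $y_M$ has zero image in $\fX_C^+$.

This holds for all $r_0$ and $x_3$. Thus ${\rm lk}_M(\tau)=0$, contrary to Proposition 3.1.1. $\;\Box$

\hd{5.3. Proof of Theorem B.} We work at level $N$. Let $\psi_1,\psi_2,\psi_3$ be odd characters with product $\theta$, such that the products $\psi_i\psi_j$ $(i\ne j)$ are non-exceptional. Let $f_i$ have type $\psi_i$, and let $u_1,u_2,c$ be cocycles representing $\kappa(f_1),\kappa(f_2),\kappa(f_3)$. By (1.2.2) there are cochains $b_i$ with $db_i=-u_i\cup c$, unique up to coboundaries. Put
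$$Z(u_1,u_2;c):=u_1\cup b_2+u_2\cup b_1+(u_1u_2)\cup c, \leqno{(5.3.1)}$$
where $u_1u_2$ is the pointwise product. Since $d(u_1u_2)=-u_1\cup u_2-u_2\cup u_1$, this is a cocycle. Up to the sign convention, it represents the sum of the uniquely defined Massey products $\langle u_1,u_2,c\rangle$ and $\langle u_2,u_1,c\rangle$.

For a character $\eta$ of finite order, let $|\eta|$ be the order of $\eta(\gamma)$. Every nonzero functional on $H^2(G,\theta)$ is some $\varphi_\tau$, so Theorem B follows from the next statement.

\hd{Theorem 5.3.2.} {\em Let $\tau\neq0$ be a $\theta$-eigenvector and $d_0\geq1$.}\\
(1) {\em If $\theta$ is even, there are an odd character $\eta$ of finite order with $|\eta|>d_0$, and cyclotomic classes $u,c$ of types $\eta,\theta\eta^{-1}$, such that $\varphi_\tau(u\cup c)\neq0$.}\\
(2) {\em If $\theta$ is odd, there are odd characters $\eta_1,\eta_2$ of finite order with $|\eta_2|>|\eta_1|>d_0$, and cyclotomic classes $u_1,u_2,c$ of types $\eta_1,\eta_2,\theta(\eta_1\eta_2)^{-1}$, such that $\varphi_\tau(Z(u_1,u_2;c))\neq0$.}

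\pf (1) By Lemma 1.3.3, $\pm\varphi_\tau(\kappa(f_1)\cup\kappa(f_2))$ is the value of ${\rm lk}_N(\tau)$ on $f_1\otimes f_2$. By Theorem 5.1.1, ${\rm lk}_N(\tau)$ is a nonzero element of a finite free module over $O[[\gamma_1-1]][1/l]$. So almost all of its specializations are nonzero.

(2) The restriction of $b_i$ to $\fT$ is an equivariant homomorphism with even character, so it factors through $\fL$. On $\wedge^2\fA$ it equals $u_i\wedge c$. Hence (5.3.1) is a cocycle on $G/\fN$, and $Z^\natural=-b_2\otimes u_1-b_1\otimes u_2$. By Lemma 1.3.3 and the definition of $\mathbf{T}$,
$$\pm\varphi_\tau(Z)=\mathbf{T}(f_2,f_3,f_1)+\mathbf{T}(f_1,f_3,f_2).$$
By Theorem 5.2.1, the sum of $\mathbf{T}$ and its transpose in the outer variables is nonzero. Now apply the Weierstrass preparation theorem in each variable. A nonzero element of $\mathcal{R}$ stays nonzero when one variable is specialized to a root of unity of large order, and then the other to one of still larger order. $\;\Box$

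\sect{6. Pseudo-nullity}

\hd{6.1. A deformation in two variables.} We work at level $N$. Let $\Theta$ be the finite set of characters with $H^2(G,\theta)\neq0$. Choose $d_0$ such that $\theta\eta$ is non-exceptional whenever $\theta\in\Theta$ and $|\eta|>d_0$. Apply Theorem 5.3.2 repeatedly, each time to a $\tau$ that kills the classes already obtained. We get cyclotomic classes $u_1,\dots,u_r$ whose types $\eta_i$ have finite order, with
$$d_0<|\eta_1|<\dots<|\eta_r|.$$
For each $\theta\in\Theta$, the space $H^2(G,\theta)$ is spanned by classes $u_i\cup c$ if $\theta$ is even, and by classes $Z(u_i,u_j;c)$ with $i\neq j$ if $\theta$ is odd. Since $l$ is odd, a product $\eta=\prod\eta_i^{a_i}$ with $|a_i|\leq2$, not all zero, has $|\eta|>d_0$. Hence
$$\theta\eta\mbox{ is non-exceptional for every such $\eta$ and every }\theta\in\Theta. \leqno{(6.1.1)}$$

Choose $n_0\geq1$ such that all $\eta_i$ factor through $\Gal(K_{n_0}/\Q)$. Let $k=K_n$ with $n\geq n_0$, and put $G_k:=\Gal(\Omega_N/k)$. Then $u:=\sum_iu_i|_{G_k}$ is a homomorphism $G_k\to C$, so it factors through $\Gal(\tilde k/k)$. For any character $\theta$ of $\Delta\times\Gamma$, let $G_k$ act on $R:=C[[\varepsilon,t]]$ by
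$$\theta\cdot\exp(\varepsilon u+t\log\chi).$$
Cohomology with coefficients in $R$ means the limit over its Artinian quotients. It is finitely generated over $R$, and $H^2$ commutes with base change because $G_k$ has cohomological dimension at most $2$.

\hd{Proposition 6.1.2.} {\em The $R$-module $H^2(G_k,R)$ has finite length.}

\pf Its reduction modulo $\varepsilon$ is a base change of the torsion Iwasawa module $H$ of (3.1.2), so it has finite length. It suffices to show that $\varepsilon^2$ kills $H^2(G_k,R)$. The reduction of this module modulo $(\varepsilon,t)$ is
$$H^2(G_k,\theta)=\bigoplus_{\theta_1}H^2(G,\theta_1),$$
where $\theta_1$ runs over the elements of $\Theta$ that agree with $\theta$ on $G_k$. By Nakayama's lemma, it is enough to lift each of our spanning classes to an element killed by $\varepsilon^2$.

In each case, (6.1.1) and (1.2.2) show that the cyclotomic class $c$ lifts to a class $c(t)$ of $G$ for the twist of its type by $\exp(t\log\chi)$. By restriction, $c(t)\in H^1(G_k,R/\varepsilon)$.

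Consider $u_i\cup c\in H^2(G,\theta_1)$. The connecting map for multiplication by $\varepsilon$ sends $c(t)$ to an element killed by $\varepsilon$. Its reduction is $u\cup c=\sum_hu_h\cup c$. The term with index $h\neq i$ comes from $H^2(G,\theta_1\eta_h\eta_i^{-1})=0$. So we have lifted $u_i\cup c$.

Consider $Z(u_i,u_j;c)\in H^2(G,\theta_1)$. All the characters $\theta_1\eta_h(\eta_i\eta_j)^{-1}$ are non-exceptional. Thus every $u_h\cup c(t)$ vanishes, and $c(t)$ lifts to $H^1(G_k,R/\varepsilon^2)$. At $t=0$ the lift is $c+\varepsilon\sum_hb_h$, where the $b_h$ are cochains on $G$ with $db_h=-u_h\cup c$. The connecting map for $\varepsilon^2$ gives an element killed by $\varepsilon^2$, with reduction
$$\sum_{h,h'}\Big(u_h\cup b_{h'}+\frac12(u_hu_{h'})\cup c\Big).$$
The terms belonging to an unordered pair $\{h,h'\}$ form a cocycle on $G$ with character $\theta_1\eta_h\eta_{h'}(\eta_i\eta_j)^{-1}$. By (6.1.1), only $\{h,h'\}=\{i,j\}$ contributes, and it gives $Z(u_i,u_j;c)$. $\;\Box$

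\hd{6.2. Proof of Theorem A.} Let $\tilde\Lambda:=\Z_l[[\Gal(\tilde k/k)]]$, and let $\tilde H:=\varprojlim H^2(\mathcal{O}_{k'}[1/l],\Z_l(1))$, where $k'$ runs over the finite layers of $\tilde k/k$. This finitely generated $\tilde\Lambda$-module is the second cohomology of $G_k$ with coefficients in $\tilde\Lambda(1)$, so it commutes with base change.

Suppose that its support contains a prime $(f)$ of height one. Let $\bar f$ be the image of $f$ in $\Z_l[[\Gal(F_N/k)]]$. It is not a unit, and its zero locus lies in the support of $H(-1)$. By (1.1.1) and (3.1.2), $H$ is finitely generated over $\Z_l$. Hence $l\nmid\bar f$, and $\bar f$ vanishes at some $C$-valued character. Choose $\theta$ in 6.1 so that this specialization of $\tilde\Lambda(1)$ is $C(\theta)$. Then the $G_k$-module $R$ is the base change of $\tilde\Lambda(1)$ along a homomorphism $\tilde\Lambda\to R$ that sends $f$ into the maximal ideal. So the support of $\tilde H\otimes_{\tilde\Lambda}R=H^2(G_k,R)$ has positive dimension, contrary to Proposition 6.1.2. Therefore $\tilde H$ is pseudo-null.

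Let $X'(\tilde k)$ be the largest quotient of $X(\tilde k)$ in which the primes over $l$ split completely. Put $P:=\bigoplus_{v|l}\Z_l[[\Gal(\tilde k/k)/D_v]]$, where $D_v$ is the decomposition group. There are exact sequences
$$0\to X'(\tilde k)\to\tilde H\to P\to\Z_l\to0,\qquad P\to X(\tilde k)\to X'(\tilde k)\to0.$$
As $k$ is imaginary, $\Gal(\tilde k/k)$ has rank at least $2$ and $\Z_l$ is pseudo-null. The first sequence shows that $X'(\tilde k)$ and $P$ are pseudo-null. By the second, so is $X(\tilde k)$. $\;\Box$

\hd{6.3. Proof of Corollary C.} For regular $l$, freeness follows from [S1; Theorem 1] and the Deligne--Ihara conjecture, proved in [HaM] and [Br].

Conversely, suppose that the Lie algebra is free on the Soul\'e elements, and take $N=2$. By the proof of [S1; Theorem 3], $\Gal(\Omega_2/\Q(\mu_l))$ has a free pro-$l$ quotient $\Phi$ of rank $(l+1)/2$. Since Leopoldt's conjecture holds for $\Q(\mu_l)$, the map to $\Gamma$ factors through $\Phi$. Its kernel $\Phi_0\subset\Phi$ is a free quotient of $\fG$ with abelianization $\Lambda^{(l-1)/2}$. By (1.1.1), this abelianization is $\fA$. The map
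$$\fT\longrightarrow[\Phi_0,\Phi_0]/[[\Phi_0,\Phi_0],\Phi_0]=\wedge^2\fA$$
then splits (1.3.1) over $\Lambda$. By Theorem 5.1.1, $\fX^+=0$. By Kummer duality, the minus part of the $l$-class group of $\Q(\mu_l)$ is trivial, so $l$ is regular. $\;\Box$

\begin{flushleft}
{\bf References}\\
{[AMR]} D. Abramovich, K. Matsuki, S. Rashid, A note on the factorization theorem of toric birational maps after Morelli and its toroidal extension, Tohoku Math. J. {\bf 51} (1999), 489--537.\\
{[AT]} A. Alekseev, C. Torossian, The Kashiwara--Vergne conjecture and Drinfeld's associators, Ann. of Math. {\bf 175} (2012), 415--463.\\
{[AR]} A. Ash, L. Rudolph, The modular symbol and continued fractions in higher dimensions, Invent. Math. {\bf 55} (1979), 241--250.\\
{[Br]} F. Brown, Mixed Tate motives over $\Z$, Ann. of Math. {\bf 175} (2012), 949--976.\\
{[Bu]} C. Busuioc, The Steinberg symbol and special values of $L$-functions, Trans. Amer. Math. Soc. {\bf 360} (2008), 5999--6015.\\
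{[By]} V. A. Bykovskii, Generating elements of the annihilating ideal for modular symbols, Funct. Anal. Appl. {\bf 37} (2003), 263--272.\\
{[CRR]} S. Charlton, D. Radchenko, D. Rudenko, Multiple polylogarithms and the Steinberg module, preprint, 2025.\\
{[FW]} B. Ferrero, L. Washington, The Iwasawa invariant $\mu_p$ vanishes for abelian number fields, Ann. of Math. {\bf 109} (1979), 377--395.\\
{[Fu]} S. Fujii, On Greenberg's generalized conjecture for CM-fields, J. Reine Angew. Math. {\bf 731} (2017), 259--278.\\
{[FK]} T. Fukaya, K. Kato, On conjectures of Sharifi, Kyoto J. Math. {\bf 64} (2024).\\
{[Go]} A. B. Goncharov, The dihedral Lie algebras and Galois symmetries of $\pi_1^{(l)}(\mathbb{P}^1-(\{0,\infty\}\cup\mu_N))$, Duke Math. J. {\bf 110} (2001), 397--487.\\
{[Gr]} R. Greenberg, Iwasawa theory -- past and present, Adv. Stud. Pure Math. {\bf 30} (2001), 335--385.\\
{[HaM]} R. Hain, M. Matsumoto, Weighted completion of Galois groups and Galois actions on the fundamental group of $\mathbb{P}^1-\{0,1,\infty\}$, Compositio Math. {\bf 139} (2003), 119--167.\\
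{[HiM]} H. Hirano, M. Morishita, Arithmetic topology in Ihara theory II, arXiv:1906.00627.\\
{[Ih]} Y. Ihara, Profinite braid groups, Galois representations and complex multiplications, Ann. of Math. {\bf 123} (1986), 43--106.\\
{[KMT]} H. Kodani, M. Morishita, Y. Terashima, Arithmetic topology in Ihara theory, arXiv:1608.07926.\\
{[LLSWW]} Y. H. J. Lam, Y. Liu, R. Sharifi, P. Wake, J. Wang, Generalized Bockstein maps and Massey products, arXiv:2004.11510.\\
{[Ma]} D. Marshall, Greenberg's conjecture and cyclotomic towers, arXiv:math/0109229.\\
{[Mc]} W. McCallum, Greenberg's conjecture and units in multiple $\Z_p$-extensions, Amer. J. Math. {\bf 123} (2001), 909--930.\\
{[MS]} W. McCallum, R. Sharifi, A cup product in the Galois cohomology of number fields, Duke Math. J. {\bf 120} (2003), 269--310.\\
{[Mi]} J. Minardi, Iwasawa modules for $\Z_p^d$-extensions of algebraic number fields, Thesis, University of Washington, 1986.\\
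{[Mo]} R. Morelli, The birational geometry of toric varieties, J. Algebraic Geom. {\bf 5} (1996), 751--782.\\
{[NSW]} J. Neukirch, A. Schmidt, K. Wingberg, Cohomology of number fields, Second edition, Springer, 2008.\\
{[Ng]} T. Nguyen Quang Do, On Greenberg's generalized conjecture for families of number fields, arXiv:2505.07529.\\
{[S1]} R. Sharifi, Relationships between conjectures on the structure of pro-$p$ Galois groups unramified outside $p$, arXiv:math/0104116.\\
{[S2]} R. Sharifi, On Galois groups of unramified pro-$p$ extensions, Math. Ann. {\bf 342} (2008), 297--308.\\
{[S3]} R. Sharifi, A reciprocity map and the two-variable $p$-adic $L$-function, Ann. of Math. {\bf 173} (2011), 251--300.\\
{[S4]} R. Sharifi, Through the lens of the Eisenstein ideal, arXiv:2610.04943.\\
{[SV]} R. Sharifi, A. Venkatesh, Eisenstein cocycles in motivic cohomology, Compos. Math. {\bf 160} (2024).\\
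{[Ta]} J. Tate, Relations between $K_2$ and Galois cohomology, Invent. Math. {\bf 36} (1976), 257--274.\\
{[Th]} F. Thaine, On the ideal class groups of real abelian number fields, Ann. of Math. {\bf 128} (1988), 1--18.\\
{[Wl]} J. W\l odarczyk, Decomposition of birational toric maps in blow-ups and blow-downs, Trans. Amer. Math. Soc. {\bf 349} (1997), 373--411.
\end{flushleft}

\end{document}
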